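\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{main-theorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem*{old-thm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}_h}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Non-concentration beyond the logarithmic rate]{Semiclassical Non-concentration beyond the Logarithmic Rate}
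\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Christianson proved that an eigenfunction of a semiclassical operator $P(h)$ has mass at least $c/\log(1/h)$ outside a neighbourhood of a closed hyperbolic orbit, and asked for a global condition which removes the logarithm. With no global hyperbolicity assumption, we prove
\[
\|u\|\le C(\log(1/h)/h)\|P(h)u\|+C\sqrt{\Gamma}\,\|(I-A)u\|,
\]
where $A$ localizes near the orbit and $\Gamma\le C\log(1/h)$ is determined by the trajectories that lose expansion on returning to it. If the stable and unstable manifolds are transverse, as they are for a generic metric, then $\Gamma=o(\log(1/h))$. On surfaces, transversality is exactly the condition on the energy surface under which the logarithmic rate can be improved. For almost every random conformal perturbation of an analytic metric we gain a power of the logarithm. We also give a sufficient condition, and a necessary one, for removing the logarithm altogether.
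\end{abstract}
\maketitle

\section{Introduction}

We begin with two consequences for the Laplacian. Let $(X,g)$ be a compact Riemannian manifold, let $U$ be a small neighbourhood of a closed hyperbolic geodesic, and suppose
\[
-\Delta_gu=\lambda^2u,\qquad \|u\|_{L^2(X)}=1.
\]
Extending work of Colin de Verdi\`ere-Parisse \cite{CVP} and Burq-Zworski \cite{BZ}, Christianson \cite{Ch1} proved that the mass of $u$ outside $U$ is at least $c/\log\lambda$. The integrable examples of \cite{CVP} attain this rate. We show that they are exceptional. If the stable and unstable manifolds of the geodesic, taken with both orientations, intersect transversally, then
\begin{equation}\label{generic}
\log\lambda\int_{X\setminus U}|u|^2dx\longrightarrow\infty,\qquad\lambda\to\infty.
\end{equation}
By the Kupka-Smale theorem for geodesic flows \cite{CP}, there is a residual set of smooth metrics on $X$ for which every closed hyperbolic geodesic has this transversality property.

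The second application is quantitative. In \S\ref{random} we multiply an arbitrary real analytic metric by a random smooth conformal factor, which may be taken as close to $1$ as we wish. Almost surely, every closed hyperbolic geodesic of the new metric satisfies, for some $\kappa>0$,
\begin{equation}\label{power}
\int_{X\setminus U}|u|^2dx\ge\frac{c}{(\log\lambda)^{1-\kappa}},\qquad\lambda\gg1.
\end{equation}
Neither result assumes anything about curvature, ergodicity or dimension.

For the general statement, let $X$ be a compact $n$-dimensional manifold without boundary. Let $P=P(h)$ be a selfadjoint semiclassical pseudodifferential operator whose principal symbol $p$ is real, independent of $h$, and elliptic at fibre infinity, with $dp\ne0$ on $p^{-1}(0)$. Write $\phi_t=\exp tH_p$. Let $\gamma\subset p^{-1}(0)$ be a closed orbit, and assume that the sum $\Lambda$ of its positive Lyapunov exponents is not zero. We also allow $\gamma$ to be a finite union of closed orbits with the same $\Lambda$. We call $\gamma$ \emph{loxodromic} if its linearized Poincar\'e maps have no eigenvalue on the unit circle.

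For $A$ microlocalized near $\gamma$, the known estimate is
\begin{equation}\label{old}
\|u\|\le C\frac{\log(1/h)}{h}\|Pu\|+C\sqrt{\log(1/h)}\,\|(I-A)u\|.
\end{equation}
It is the main theorem of \cite{Ch1} for loxodromic orbits without negative multipliers, and of \cite{Ch2} for non-resonant semi-hyperbolic orbits. (The arXiv versions of those papers print $\sqrt{\log(1/h)}$ in the first term too. The quasimodes of Eswarathasan-Nonnenmacher \cite{EN} show that the full logarithm is needed there.) A remark at the end of \cite[\S6]{Ch1} asks for a global geometric condition which would eliminate the logarithm. Our answer is in terms of the following quantity.

Fix a Riemannian metric on $T^*X$ and an open neighbourhood $\cU_0$ of $\gamma$. For the trajectory segment of length $t$ starting at $\rho$, put
\begin{align*}
J_t(\rho)&=\text{the product of those singular values of }d\phi_t(\rho)\text{ which exceed }1,\\
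L(\rho,t)&=\big|\{s\in[0,t]:\phi_s(\rho)\notin\cU_0\}\big|.
\end{align*}
Thus $J_t\ge1$ is the largest factor by which $d\phi_t$ expands the volume of a subspace, and $t^{-1}\log J_t\to\Lambda$ uniformly on $\gamma$. We call the segment \emph{refocusing} if
\[
J_t(\rho)\le e^{(1-\theta)\Lambda t},\qquad\theta:=\frac1{300n},
\]
and we define
\[
\Gamma_\delta(T)=\sup\Big\{\frac{1+t}{1+L(\rho,t)}:\ |p(\rho)|\le\delta,\ 0\le t\le T,\ (\rho,t)\text{ is refocusing}\Big\}.
\]
Roughly, $1/\Gamma_\delta$ is the smallest fraction of its time that a refocusing segment spends away from $\gamma$.

\begin{main-theorem}
There are a neighbourhood $\cU$ of $\gamma$ and constants $C,\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, and let the principal symbol of $A\in\Psi_h^0$ vanish outside $\cU$. Then for $0<h<h_0(\delta,A)$ and real $|z|\le\delta/2$,
\begin{equation}\label{main}
\|u\|\le C\frac{\log(1/h)}{h}\|(P-z)u\|+C\sqrt{\Gamma_\delta\big(C\log(1/h)\big)}\,\|(I-A)u\|.
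\end{equation}
In particular, if $\|u\|=1$ and $Pu=\cO(h^\infty)$, then
$\|(I-A)u\|^2\ge c/\Gamma_\delta(C\log(1/h))$.
\end{main-theorem}

Since $1\le\Gamma_\delta(T)\le1+T$, this contains \eqref{old}. The next theorem says when it is strictly better.

\begin{theorem}\label{dichotomy}
Let $\gamma$ be loxodromic, with stable and unstable manifolds $W^s,W^u\subset p^{-1}(0)$.

\textup{(a)} Suppose $W^s$ and $W^u$ are transverse in $p^{-1}(0)$. Then $\cU$ and $C$ can be chosen so that for every $\epsilon>0$, and all sufficiently small $h$ and $|z|$,
\[
\|u\|\le C\frac{\log(1/h)}{h}\|(P-z)u\|+\epsilon\sqrt{\log(1/h)}\,\|(I-A)u\|.
\]

\textup{(b)} Suppose $n=2$, $\gamma$ is a single orbit, and $W^s$ is tangent to $W^u$ somewhere. Then there is a smooth $a>0$, equal to $1$ near $\gamma$ and outside a compact set, with the following property. If $P$ has principal symbol $ap$ and $A$ has principal symbol $1$ near $\gamma$, there are $z(h)\to0$ and $u(h)$ with
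\[
\|u\|=1,\qquad\|(P-z)u\|\le Ch^{1.01},\qquad\|(I-A)u\|^2\le C/\log(1/h).
\]
\end{theorem}

So on a surface, the logarithmic rate can be improved for every operator with a given characteristic set if and only if $\gamma$ has no homoclinic tangency.

We next consider the estimate with no loss in the second term:
\begin{equation}\label{nolog}
\|u\|\le C\frac{\log(1/h)}{h}\|(P-z)u\|+C\|(I-A)u\|,\qquad h,|z|\ll1.
\end{equation}
Say that a sequence of segments $(\rho_k,t_k)$ \emph{concentrates on} $\gamma$ if $t_k\to\infty$ and the fraction of time spent outside any given neighbourhood of $\gamma$ tends to $0$.

\begin{theorem}\label{removal}
\textup{(a)} Suppose every sequence concentrating on $\gamma$ satisfies
\[
\liminf t_k^{-1}\log J_{t_k}(\rho_k)>(1-\theta)\Lambda.
\]
Then \eqref{nolog} holds whenever the principal symbol of $A$ is supported close enough to $\gamma$.

\textup{(b)} Suppose \eqref{nolog} holds for some $A$ with principal symbol $1$ near $\gamma$. Then every sequence concentrating on $\gamma$ satisfies
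\[
\liminf t_k^{-1}\max_{0\le t\le t_k}\log J_t(\rho_k)>0.
\]
\end{theorem}

Lower bounds without a logarithm are known for Anosov geodesic flows, by Anantharaman \cite{An} and Anantharaman-Nonnenmacher \cite{AN}, and for nonpositively curved surfaces, by Rivi\`ere \cite{Ri}. On Anosov surfaces Dyatlov-Jin-Nonnenmacher \cite{DJN} prove much more; see the survey \cite{No}. All of these use a continuous unstable bundle on the whole energy surface. Theorem \ref{removal}(a) only needs a cone condition on the returns to $\gamma$ (Remark \ref{cones}). It applies, for instance, to Donnay's metrics on the sphere \cite{Do}. In scattering theory, the effect of homoclinic orbits on resonances is studied in depth by Bony-Fujii\'e-Ramond-Zerzeri \cite{BFRZ}.

Two questions remain open. We do not know whether the condition in Theorem \ref{removal}(b) is sufficient, or whether \eqref{power} holds almost surely with $\kappa=1$. The latter is a nonlinear relative of a question of Bochi-Fayad \cite{BF} on sparse matrix products; see \cite{FK,AR}.

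As in \cite{BZ,Ch1}, the Main Theorem is proved by adding absorption away from $\gamma$. For a large fixed $\tau$ and $\Re s\ge0$, let
\[
V_s=e^{-i\tau P/h}e^{-sB},\qquad B=(I-A)^*(I-A),\qquad N=\Big\lceil\frac{6n\log(1/h)}{\Lambda\tau}\Big\rceil.
\]
Let $\chi\in C_c^\infty((-3\delta/4,3\delta/4);[0,1])$ equal $1$ near $[-\delta/2,\delta/2]$. Absorption of strength $\Gamma$ gives polynomial decay in logarithmic time.

\begin{theorem}\label{strong}
There are $\tau$, $C$ and $\cU$, independent of $\delta$ and $A$, such that for small $h$ there is $s_0=s_0(h)$ with
$0<s_0\le\min\big(C\Gamma_\delta(N\tau),\tfrac16\log(1/h)\big)$ and
\[
\|V_s^N\chi(P)\|\le h^2\qquad\text{for }\Re s=s_0,\ |s|\le\log^2(1/h).
\]
\end{theorem}

The three-lines theorem, which is applied in \cite{BZ,Ch1} to the spectral parameter, is applied here to the strength $s$. It gives the following.

\begin{theorem}\label{weak}
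For $s=s_0/\log(1/h)$ and small $h$, we have $\|V_s^N\chi(P)\|\le1/e$.
\end{theorem}

The strategy of Theorem \ref{strong} is to balance dispersion beyond the Ehrenfest time against the number of trajectories. It is due to Anantharaman \cite{An}; see also Nonnenmacher-Zworski \cite{NZ} and, for strong damping, Schenck \cite{Sc}. In place of global hyperbolicity we use a determinant inequality, a shadowing argument, and Yomdin's theory. That homoclinic tangencies produce elliptic orbits goes back to Newhouse \cite{Ne}. Perturbing one piece of a trajectory by a product vanishing on the other pieces is an idea used by Kaloshin-Hunt \cite{KH}.

Background is collected in \S\ref{prelim}. In \S\ref{paths} we bound $V_s^N$ by an integral over pseudo-orbits, which is analyzed in \S\ref{shadow}. Theorem \ref{strong} is proved in \S\ref{proof-strong}, and Theorem \ref{weak} and the Main Theorem in \S\ref{proof-main}. Theorems \ref{dichotomy} and \ref{removal} are proved in \S\ref{homoclinic}, and \eqref{power} in \S\ref{random}.

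\section{Preliminaries}\label{prelim}

We work with half-densities and use the calculus of \cite{Zw}. This includes the classes $S_\varrho$, $\varrho<1/2$, of compactly supported symbols with $\partial^\alpha a=\cO(h^{-\varrho|\alpha|})$, in which Egorov's theorem holds for bounded times. Fix $\delta_0$ so that $W=p^{-1}([-\delta_0,\delta_0])$ is compact and $dp\ne0$ on $W$.

For $x=(q,\eta)\in T^*\R^n$ let $G_x(q')=(\pi h)^{-n/4}e^{i\langle\eta,q'-q\rangle/h-|q'-q|^2/2h}$. Take a finite atlas of $X$ and cutoffs with $\sum\vartheta_i^2=1$, and put $e_{i,x}=\vartheta_iG_x$ in the $i$th chart. Then
\begin{equation}\label{identity}
u=\sum_i(2\pi h)^{-n}\int\langle u,e_{i,x}\rangle e_{i,x}\,dx.
\end{equation}
Modulo $\cO(h^\infty)$, only points $x$ over a compact neighbourhood of $\supp\vartheta_i$ in the chart contribute, and we regard them as points of $T^*X$.

We recall how these states propagate \cite{CR,PU}. Fix $t$, choose charts near $x$ and $\phi_t(x)$, and let $M=d\phi_t(x)$. Up to a unimodular factor and an error $\cO_{L^2}(h^{1/2})$, uniform for $x\in W$, the state $e^{-itP/h}G_x$ is obtained from $G_0$ by the metaplectic operator of $M$ followed by translation to $\phi_t(x)$. Pairing the Gaussian Wigner functions gives, with $w=y-\phi_t(x)$,
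\begin{equation}\label{overlap}
|\langle e^{-itP/h}G_x,G_y\rangle|=\frac{2^{n/2}e^{-\langle(I+MM^*)^{-1}w,w\rangle/2h}}{\det(I+MM^*)^{1/4}}+\cO_t(h^{1/2}).
\end{equation}

We need two results of Yomdin. Let $f$ be a $C^\infty$ map of a $2n$-dimensional Riemannian manifold. An \emph{$N$-chart} is a map $\psi$ from $[0,1]^{2n}$ to the manifold such that the derivatives of $f^j\circ\psi$ of orders $1,\dots,4n$ are bounded by $1$ for $0\le j\le N$.

\begin{old-thm}[Yomdin-Gromov \cite{Y2,Gr}; see also \cite{Bu}]
Given a compact invariant set and $\epsilon>0$, there are $r_0,C>0$ such that for every $x$ in that set and every $N$, the Bowen ball
$\{y:d(f^jy,f^jx)\le r_0,\ 0\le j\le N\}$
is covered by the images of at most $Ce^{\epsilon N}$ $N$-charts. The constants depend on $f$ only through bounds for finitely many derivatives.
\end{old-thm}

\begin{old-thm}[Quantitative Sard theorem \cite{Y1}]
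If the derivatives of $F:[0,1]^{2n}\to\R$ of orders $1,\dots,4n$ are bounded by $1$, then $F(\{|dF|\le\eta\})$ has measure at most $C_n\sqrt\eta$.
\end{old-thm}

Until the end of \S\ref{proof-main}, $f=\phi_\tau$.

\begin{lemma}\label{count}
Given $\epsilon>0$, there are $K$ and a neighbourhood $\cU'$ of $\gamma$ such that, for all $N$ and $\nu$, the set of $x\in W$ with $\#\{j<N:f^jx\notin\cU'\}\le\nu$ is covered by at most $K^{1+\nu}e^{\epsilon N}$ $N$-charts.
\end{lemma}

\begin{proof}
Take $r_0$ from the Yomdin-Gromov theorem for $\epsilon/2$, and cover $W$ by $K_0$ balls of radius $r_0/2$. The iterates of $f$ are equicontinuous on $\gamma$. After enlarging $K_0$, there are therefore $K_0$ orbits of $f$ such that every orbit in $\gamma$ stays within $r_0/4$ of one of them. Given $m$, choose $\cU'$ so that every orbit starting in $\cU'$ stays within $r_0/2$ of one of them for $m$ steps.

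Cut $\{0,\dots,N\}$ into blocks of length $m$. If the orbit of $x$ begins a block in $\cU'$, record which of the $K_0$ orbits it follows. In each other block, record a ball for each step. There are at most $(2K_0)^{1+N/m}K_0^{m(1+\nu)}$ records, and points with the same record lie in one Bowen ball. Now take $m$ large.
\end{proof}

Finally, there is a neighbourhood $\cU_*$ of $\gamma$ such that
\begin{equation}\label{local}
J_t(\rho)\ge ce^{(1-\theta/2)\Lambda t}\quad\text{for every segment contained in }\cU_*.
\end{equation}
This is the usual cone argument. Over $\gamma$, split the tangent bundle invariantly as $E^u\oplus E^{cs}$, where $E^u$ carries the positive exponents, and extend the splitting smoothly. In adapted norms the cone $\{|v^u|\ge|v^{cs}|\}$ is forward invariant near $\gamma$, and the off-diagonal blocks of the linearized equation are small there. On a plane of dimension $\dim E^u$ in the cone, the logarithmic growth rate of the projected volume is thus close to a function with mean $\Lambda$ on each orbit of $\gamma$.

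\section{Wave Packets and Pseudo-orbits}\label{paths}

Let $r_h=h^{1/2-1/(20n)}$. A \emph{pseudo-orbit} is a sequence $y=(y_0,\dots,y_N)$ in $W$ with $d(y_{j+1},f(y_j))\le r_h$. For $x\in W$, $M=df(x)$ and $w\in T_{f(x)}(T^*X)$, put
\begin{gather*}
D(x)=\det(I+MM^*)^{1/2},\qquad q_x(w)=\langle(I+MM^*)^{-1}w,w\rangle,\\
k(\exp_{f(x)}w,x)=C_0h^{-n}\Big(D(x)^{-1/2}e^{-q_x(w)/(C_0h)}+h^{1/6}\Big)\mathbf 1_{|w|\le r_h}.
\end{gather*}
Note that $1\le D\le2^nJ_\tau$. The constants $C_0$ and $C_1$ are \emph{independent of $\tau$}, while $h_0$ and other constants may depend on it. Since $h^{1/6-n}r_h^{2n}\to0$, Gaussian integration gives
\begin{equation}\label{mass}
\int k(y,x)\,dy\le C_1D(x)^{1/2}.
\end{equation}

\begin{lemma}\label{step}
Let $0\le\Re s\le\frac16\log(1/h)$ and $|s|\le\log^2(1/h)$. If $C_0$ is large, then uniformly for $x\in W$,
\[
V_se_{i,x}=\sum_{i'}\int c_{i'}(y)e_{i',y}\,dy+\cO(h^\infty),
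\]
where $\sum_{i'}|c_{i'}(y)|$ is at most $k(y,x)$, and at most $e^{-\Re s}k(y,x)$ if $x\notin\cU$.
\end{lemma}

\begin{proof}
Let $r=h^{1/2-1/(40n)}$. Let $X_1,X_2,\dots$ quantize nested cutoffs, equal to $1$ on the ball of radius $r/2$ about $x$ and supported in the ball of radius $r$. Then $\|[B,X_{l+1}]\|=\cO(h^{1/2})$ and $[B,X_{l+1}]X_l=\cO(h^\infty)$. Put $w(t)=e^{-tsB}e_{i,x}$ for $0\le t\le1$. As $e^{-tsB}$ is a contraction, Duhamel's formula gives
\[
\sup_t\|(I-X_{l+1})w(t)\|\le C_l|s|h^{1/2}\sup_t\|(I-X_l)w(t)\|+\cO(h^\infty).
\]
By induction $w(1)$ is microlocalized within distance $r$ of $x$. By Egorov's theorem $V_se_{i,x}$ is microlocalized within distance $Cr\ll r_h$ of $f(x)$. When we apply \eqref{identity} to it, we may therefore restrict to $d(y,f(x))\le r_h$.

Let $b\ge0$ be the principal symbol of $B$, so that $b=1$ outside $\cU$. We have $(B-b(x))e_{i,x}=\cO(h^{1/2})$, and hence
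\[
e^{-sB}e_{i,x}=e^{-sb(x)}e_{i,x}+\cO(|s|h^{1/2}).
\]
Also $e_{i,x}=\vartheta_i(x)G_x+\cO(h^{1/2})$. Now apply \eqref{overlap}. The errors total at most $h^{1/3}\le e^{-\Re s}h^{1/6}$. Passing from chart norms to the Riemannian norm changes $D$ and $q_x$ by factors bounded independently of $M$, so $C_0$ does not depend on $\tau$.
\end{proof}

For a pseudo-orbit put $\nu(y)=\#\{j<N:y_j\notin\cU\}$.

\begin{proposition}\label{pathsum}
For $s$ as in Lemma \ref{step} and $N=\cO(\log(1/h))$,
\begin{equation}\label{integral}
\|V_s^N\chi(P)\|\le Ch^{-n}\int_{|p(y_0)|\le4\delta/5}e^{-\nu(y)\Re s}\prod_{j<N}k(y_{j+1},y_j)\,dy_0\cdots dy_N+\cO(h^\infty).
\end{equation}
\end{proposition}

\begin{proof}
Expand $\chi(P)u$ by \eqref{identity}. The coefficients are $\cO(h^{-n})\|u\|$, and the region $|p|>4\delta/5$ is negligible. Now apply Lemma \ref{step} $N$ times. The energy changes by $\cO(Nr_h)$, so all points stay in $W$. By \eqref{mass}, the errors are multiplied by at most $C^N=h^{-\cO(1)}$.
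\end{proof}

\section{Determinants and Shadowing}\label{shadow}

For a pseudo-orbit $y=(y_0,\dots,y_l)$, put $F_j=\exp_{y_{j+1}}^{-1}\circ f\circ\exp_{y_j}$ and
\[
\Phi_y(v_0,\dots,v_l)=\big(v_{j+1}-F_j(v_j)\big)_{j<l},\qquad\cL_y=d\Phi_y(0).
\]
The zeros of $\Phi_y$ are the true orbits near $y$. We use $\ell^2$ norms, and let $\sigma(y)^2$ be the least eigenvalue of $\cL_y\cL_y^*$ (with $\sigma=1$ if $l=0$). Thus $\cL_y$ has a right inverse of norm $1/\sigma(y)$. Each component of $\Phi_y$ involves only two of the $v_j$. Hence, uniformly in $l$,
\begin{equation}\label{lip}
\|d\Phi_y(v)-\cL_y\|\le C\max_j|v_j|,\qquad|\sigma(y)-\sigma(y')|\le C\max_jd(y_j,y_j').
\end{equation}
The next lemma is our substitute for hyperbolicity.

\begin{lemma}\label{det}
For a true orbit $x=(x_0,\dots,x_l)$ with $l\ge1$,
\[
\det(\cL_x\cL_x^*)^{1/2}\ge J_{l\tau}(x_0),\qquad\sigma(x)\ge\frac{J_{l\tau}(x_0)}{2\prod_{j<l}D(x_j)}.
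\]
\end{lemma}

\begin{proof}
Let $H=\cL_x\cL_x^*$ and $M_j=df^j(x_0)$. The map $v\mapsto(v_0,\cL_xv)$ is triangular with determinant $1$, and $\ker\cL_x$ is parametrized by $v_0\mapsto(M_jv_0)_j$. Therefore
\[
\det H=\det\sum_{j=0}^lM_j^*M_j\ge\det(I+M_l^*M_l)\ge J_{l\tau}(x_0)^2.
\]
The block diagonal part $H_0$ of $H$ has blocks $I+df(x_j)df(x_j)^*$. So $H_0\ge I$ and $\det H_0=\prod D(x_j)^2$. The positive matrix $H'=H_0^{-1/2}HH_0^{-1/2}$ has trace equal to its size $m$. By the inequality of arithmetic and geometric means, any $m-1$ of its eigenvalues have product at most $(m/(m-1))^{m-1}<4$. Hence $H'\ge\frac14\det H'$, and so $H\ge\frac14\det H/\det H_0$.
\end{proof}

In the next two lemmas $N=\cO(\log(1/h))$ and $h$ is small. A true orbit $(x_0,\dots,x_l)$ \emph{shadows} $y$ if $d(x_j,y_j)\le h^{1/4}$ for $j\le l$.

\begin{lemma}\label{shadowing}
Let $y$ be a pseudo-orbit of length $N$. Suppose every true orbit of length $l\le N$ which shadows $y$ has $\sigma\ge h^{1/10}$. Then $y$ is shadowed by a true orbit of length $N$.
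\end{lemma}

\begin{proof}
We use induction on $l$, the case $l=0$ being trivial. If a shadowing orbit of length $l$ exists, then $\sigma(y_0,\dots,y_l)\ge h^{1/10}/2$ by \eqref{lip}. Let $y'=(y_0,\dots,y_{l+1})$. The one new linearized equation can be solved for $v_{l+1}$, so $\cL_{y'}$ has a right inverse $R$ with $\|R\|\le Ch^{-1/10}$.

We have $|\Phi_{y'}(0)|\le\sqrt Nr_h$. On the ball $|w|\le2\sqrt Nr_h$, the map $w\mapsto w-\Phi_{y'}(Rw)$ has derivative $\cO(\|R\|^2\sqrt Nr_h)=o(1)$. It therefore has a fixed point $w$. Then $Rw$ is a zero of $\Phi_{y'}$, and $|Rw|\le h^{1/4}$.
\end{proof}

\begin{lemma}\label{tube}
Let $x$ be a true orbit of length $N$ with $\sigma(x)\ge h^{1/10}$. After enlarging $C_1$ independently of $\tau$,
\[
\int_{\max d(y_j,x_j)\le h^{1/5}}\ \prod_{j<N}k(y_{j+1},y_j)\,dy\le\frac{C_1^{N+1}\prod_{j<N}D(x_j)^{1/2}}{J_{N\tau}(x_0)}.
\]
\end{lemma}

\begin{proof}
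Write $y_j=\exp_{x_j}v_j$. In these coordinates $\exp_{f(y_j)}^{-1}y_{j+1}=(I+o(1))\Phi_x(v)_j$, while $D$ and $q$ at $y_j$ are $1+o(1)$ times their values at $x_j$. So $k(y_{j+1},y_j)\le k_j(\Phi_x(v)_j)$, where
\[
k_j(w)=2C_0h^{-n}\Big(D(x_j)^{-1/2}e^{-q_{x_j}(w)/(2C_0h)}+h^{1/6}\Big)\mathbf 1_{|w|\le2r_h}.
\]
As in \eqref{mass}, $\int k_j$ is at most $D(x_j)^{1/2}$ times a constant independent of $\tau$.

Let $\Pi$ be the orthogonal projection onto $\ker\cL_x$, and put $\Psi=(\Pi,\Phi_x)$. Then $\|d\Psi(0)^{-1}\|\le h^{-1/10}$ and $|\det d\Psi(0)|=\det(\cL_x\cL_x^*)^{1/2}$. By \eqref{lip},
\[
d\Psi(0)^{-1}d\Psi(v)=I+\cO(h^{1/10})
\]
on the convex domain of integration. Hence $\Psi$ is injective there. Since the dimension is $\cO(\log(1/h))$, Lemma \ref{det} gives $|\det d\Psi|\ge J_{N\tau}(x_0)/2$. Change variables by $\Psi$, noting that $\Pi v$ lies in the unit ball of a space of dimension $2n$.
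\end{proof}

\section{Proof of Theorem \ref{strong}}\label{proof-strong}

We first fix the constants. Choose $\tau$ so large that $C_1\le e^{\theta\Lambda\tau}$, and $D<e^{(1+\theta)\Lambda\tau}$ on $\gamma$. Put $T=N\tau$, so that $e^{\Lambda T}\asymp h^{-6n}$. Write $\Gamma=\Gamma_\delta(T)$ and $D_*=\max_WD$. By \eqref{mass}, there is an integer $M$ such that the right side of \eqref{integral}, with the factor $e^{-\nu\Re s}$ omitted, is at most $h^{-M}$. Let $m_0=6(M+3)$.

Take $K$ and $\cU'$ from Lemma \ref{count} with $\epsilon=\theta\Lambda\tau$. Shrink $\cU'$ so that $D\le e^{(1+\theta)\Lambda\tau}$ on $\cU'$ and
\begin{equation}\label{small}
\phi_t(\cU')\subset\cU_0\cap\cU_*,\qquad|t|\le(m_0+1)\tau.
\end{equation}
Let $\cU\Subset\cU'$ be a neighbourhood of $\gamma$, and set
\[
\nu_0=\max(m_0,c_1N/\Gamma),\qquad s_0=(M+3)\log(1/h)/\nu_0.
\]
Here $c_1>0$ is so small that $c_1(1+\tau)\le\theta\tau$, and $(KD_*)^{\nu_0}\le e^{\theta\Lambda T}$ for small $h$. Then $s_0$ obeys the stated bounds. The pseudo-orbits with $\nu(y)>\nu_0$ contribute at most $h^{-M}e^{-\nu_0s_0}=h^3$ to \eqref{integral}.

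Now let $\nu(y)\le\nu_0$, and let $(x_0,\dots,x_l)$ shadow $y$. Then $|p(x_0)|\le\delta$, and at most $\nu_0$ of the points $x_j$, $j<l$, lie outside $\cU'$. We claim that
\begin{equation}\label{two}
\prod_{j<l}D(x_j)\le e^{(1+\theta)\Lambda l\tau+\theta\Lambda T},\qquad J_{l\tau}(x_0)\ge e^{(1-\theta)\Lambda l\tau-\theta\Lambda T}.
\end{equation}
The first bound is immediate. For the second, suppose first that $\nu_0=m_0$. Then either $l\le m_0$, in which case $J\ge1$ suffices, or the segment lies in $\cU_*$ by \eqref{small} and we use \eqref{local}. Suppose next that $\nu_0=c_1N/\Gamma$. By \eqref{small}, $L(x_0,l\tau)\le\tau\nu_0$. If the segment is not refocusing there is nothing to prove. If it is, then $l\tau\le\Gamma(1+\tau)\nu_0\le\theta T$, and again $J\ge1$ suffices.

By Lemma \ref{det} and \eqref{two},
\[
\sigma(x)\ge\tfrac12e^{-4\theta\Lambda T}\ge ch^{0.08}\ge h^{1/10}.
\]
Lemma \ref{shadowing} now shows that $y$ is shadowed by a true orbit of length $N$.

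Among all the orbits of length $N$ obtained in this way, choose a maximal family which is $h^{1/4}$-separated in the distance $\max_jd(x_j,x_j')$. An $N$-chart contains $\cO(h^{-n/2})$ of their initial points. By Lemma \ref{count}, the family has at most $Ch^{-n/2}e^{2\theta\Lambda T}$ members. Every $y$ with $\nu(y)\le\nu_0$ lies within $2h^{1/4}\le h^{1/5}$ of one of them. By Lemma \ref{tube} and \eqref{two}, these $y$ contribute at most
\[
Ch^{-n}\cdot h^{-n/2}e^{2\theta\Lambda T}\cdot e^{\theta\Lambda T}\cdot\frac{e^{(1/2+\theta)\Lambda T}}{e^{(1-2\theta)\Lambda T}}\le Ch^{3n/2-0.12}
\]
to \eqref{integral}. Since $\Lambda>0$ forces $n\ge2$, the theorem follows.\qed

\section{Proof of Theorem \ref{weak} and the Main Theorem}\label{proof-main}

\subsection{Proof of Theorem \ref{weak}}
The operator-valued function $F(\zeta)=e^{\zeta^2}V_{\zeta s_0}^N\chi(P)$ is entire. Since $B\ge0$, it satisfies $\|F(\zeta)\|\le|e^{\zeta^2}|$ for $\Re\zeta\ge0$. So it is bounded on the strip $0\le\Re\zeta\le1$, and $\|F\|\le1$ on $\Re\zeta=0$.

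On $\Re\zeta=1$ we have $\|F\|\le h$. This follows from Theorem \ref{strong} when $|\Im\zeta|\le\log(1/h)$, and from the Gaussian factor otherwise. The three-lines theorem gives $\|F(\zeta)\|\le h^{\Re\zeta}$, and we take $\zeta=1/\log(1/h)$.\qed

\subsection{Proof of the Main Theorem}
With $s$ as in Theorem \ref{weak}, put
\[
U_z=e^{-i\tau(P-z)/h},\qquad V=U_ze^{-sB},\qquad S=(I-e^{-sB})^{1/2}.
\]
Theorem \ref{weak} and the spectral theorem give
\[
\|V^Nu\|\le e^{-1}\|u\|+\|(I-\chi(P))u\|\le e^{-1}\|u\|+C_\delta\|(P-z)u\|.
\]
On the other hand,
\[
u-V^Nu=\sum_{j<N}V^j(I-U_z)u+\sum_{j<N}V^jU_zS^2u.
\]
The first sum has norm at most $N\tau h^{-1}\|(P-z)u\|$. For the second, $S^2\le I-e^{-2sB}$ implies, for every $v$,
\[
\sum_{j<N}\|SU_z^*(V^*)^jv\|^2\le\sum_{j<N}\big(\|(V^*)^jv\|^2-\|(V^*)^{j+1}v\|^2\big)\le\|v\|^2.
\]
By duality the second sum has norm at most $\sqrt N\|Su\|$. Since $S^2\le sB$, this is at most $\sqrt{Ns}\,\|(I-A)u\|$. Thus
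\[
(1-e^{-1})\|u\|\le(N\tau/h+C_\delta)\|(P-z)u\|+\sqrt{Ns}\,\|(I-A)u\|.
\]
As $Ns\le Cs_0\le C\Gamma_\delta(N\tau)$, this is \eqref{main}.\qed

\begin{corollary}\label{laplace}
Let $P=(-h^2\Delta_g-1)/2$, and let $\gamma$ consist of the two lifts of a closed geodesic with $\Lambda>0$. If $U\subset X$ is a small neighbourhood of the geodesic, then normalized eigenfunctions with $\lambda\ge\lambda_0(\delta)$ satisfy
\[
\int_{X\setminus U}|u|^2dx\ge c/\Gamma_\delta(C\log\lambda),
\]
where $U$, $c$ and $C$ do not depend on $\delta$.
\end{corollary}

\begin{proof}
Take $h=1/\lambda$, and choose $A$ with $\WF(I-A)\cap\gamma=\emptyset$. Every geodesic starting in the compact set $\WF(I-A)\cap p^{-1}(0)$ leaves the closed curve, so all of them leave $\overline U$ if $U$ is small. Ellipticity and propagation of singularities give
$\|(I-A)u\|\le C\|u\|_{L^2(X\setminus U)}+\cO(h^\infty)$.
\end{proof}

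\section{Proof of Theorems \ref{dichotomy} and \ref{removal}}\label{homoclinic}

\subsection{Refocusing and Jacobi Fields}\label{humps}
In this subsection $\gamma$ is loxodromic. The flow acts on the bundle $\cN=\ker dp/\R H_p$, and we call $v(t)=d\phi_tv(0)\in\cN$ a \emph{Jacobi field}. Over $\gamma$ we have $\cN=E^u\oplus E^s$. Extend this splitting and its adapted norms to a neighbourhood, and put
\[
|v|=\max(|v^u|,|v^s|),\qquad\cC=\{|v^u|\ge|v^s|\}.
\]
As in the proof of \eqref{local}, there are $\alpha>0$ and an open neighbourhood $\cU_1$ of $\gamma$ such that the following hold along trajectories in $\cU_1$.
\begin{itemize}
\item[(C1)] The cone $\cC$ is forward invariant. The function $\log|v|$ increases at rate at least $\alpha$ while $v\in\cC$, and decreases at rate at least $\alpha$ while $v\notin\cC$. In particular it has no local maximum.
\item[(C2)] In time $t$, the volume on an $(n-1)$-plane in $\cC$ is multiplied by at least $ce^{(1-\theta/2)\Lambda t}$.
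\end{itemize}
We take $\cU_1$ so small that the only complete trajectories in $\overline{\cU_1}\cap p^{-1}(0)$ are those of $\gamma$. We choose $\cU_0\Subset\cU_1$, and extend $|\cdot|$ to a Lipschitz family of norms over $W$.

Each visit to the complement of $\cU_1$ costs a definite time outside $\overline{\cU_0}$. So, on a segment spending time $L$ outside $\cU_0$,
\begin{equation}\label{visits}
\text{the times outside $\cU_1$ are covered by $C(1+L)$ unit intervals.}
\end{equation}
We call the remaining intervals \emph{stays}.

An interval $[t-\ell,t+\ell]$ on a trajectory is a \emph{hump of size $\ell$} if some nonzero Jacobi field satisfies $|v|\le2|v(t)|$ on it. A shorter interval with the same centre is then also a hump. The \emph{weight} of a hump is the time it spends outside $\cU_0$. Let $\mu_\delta(\ell)\in[0,\infty]$ be the infimum of the weights of humps of size $\ell$ in $\{|p|\le\delta\}$.

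\begin{lemma}\label{refocus}
There is $c>0$ such that every refocusing segment $(\rho,t)$ in $W$ with $\ell:=ct/(1+L)\ge1$ contains a hump of size $\ell$. In particular $L\ge\mu_\delta(\ell)$ if $|p(\rho)|\le\delta$.
\end{lemma}

\begin{proof}
Suppose the segment contains no hump of size $\ell\ge1$. Call a stay long if it lasts at least $3\ell$. At the start $a_0$ of the first long stay, if there is one, choose an $(n-1)$-plane $E\subset\cC$, and transport it by the flow.

Let another long stay start at time $a$. We claim that $E\subset\cC$ at time $a+\ell$. Otherwise, by (C1), there is $v\in E$ such that $|v|$ increases on $[a_0,a_0+\ell]$ and decreases on $[a,a+\ell]$. Its maximum over $[a_0,a+\ell]$ is attained in $[a_0+\ell,a]$, and this gives a hump of size $\ell$.

By \eqref{visits}, (C2) therefore applies on at most $C(1+L)$ intervals which miss a total time of at most $C(1+L)\ell$. Hence
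\[
\log J_t(\rho)\ge(1-\theta/2)\Lambda t-C(1+L)\ell.
\]
For small $c$ this contradicts refocusing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}(a) and of \eqref{generic}]
Given $L_0$, we claim that $\mu_\delta(\ell)>L_0$ for some $\delta>0$ and $\ell\ge1$. If not, take a limit of humps with sizes tending to infinity and energies tending to $0$, normalizing the Jacobi fields at their centres. We obtain a bounded nonzero Jacobi field along a trajectory in $p^{-1}(0)$ which spends a finite time outside $\overline{\cU_0}$. This trajectory lies in $\cU_1$ for large $|t|$, and hence in $W^s\cap W^u$. A bounded Jacobi field along it is tangent to both manifolds, which contradicts transversality.

Lemma \ref{refocus} now gives $\Gamma_\delta(T)\le1+\ell/c+(1+T)/L_0$. Here $L_0$ is arbitrary, and the constants in the Main Theorem and Corollary \ref{laplace} do not depend on $\delta$. Both statements follow.
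\end{proof}

\begin{remark}\label{cones}
Suppose a family of $(n-1)$-planes in $\cN$ is given over a neighbourhood of $\gamma$, with at least one plane over each point. Suppose it is uniformly transverse to $E^s$ and is preserved by all returns of the flow to that neighbourhood. If $\cU_1$ is small, a plane of the family enters $\cC$ within a bounded time of the start of any stay. The last step in the proof of Lemma \ref{refocus} then applies with bounded $\ell$. So $\Gamma_\delta$ is bounded and \eqref{nolog} holds.

For example, Donnay's metrics on $S^2$ \cite{Do} are negatively curved outside finitely many focusing caps. The condition $YY'\ge0$ on scalar Jacobi fields is preserved in negative curvature and by a complete passage through a cap. Hence $\int_{X\setminus U}|u|^2dx\ge c$ for every closed geodesic in the negatively curved part.
\end{remark}

\subsection{Quasimodes}
Here $\gamma$ need not be loxodromic. We assume that $A$ has principal symbol $1$ near $\overline{\cU_0}$. The time averaging below is the standard way to pass from wave packets to quasimodes; compare \cite{EN}.

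\begin{proposition}\label{quasi}
Suppose $\rho\in W$, $1\le t\le h^{-1/50}$, and $\|d\phi_s(\rho)\|\le h^{-1/20}$ for $0\le s\le t$. For small $h$ there are $z=p(\rho)+\cO(h^{1/2})$ and $u$ with
\[
\|u\|=1,\qquad\|(P-z)u\|\le Ch/t,\qquad\|(I-A)u\|^2\le C(1+L(\rho,t))/t.
\]
\end{proposition}

\begin{proof}
For integers $0\le j\le t$, let
\[
\Omega_j(a)=\exp_{\phi_j(\rho)}\big(d\phi_j(\rho)\{|v|\le ah^{1/4}\}\big).
\]
As $d\phi_j$ is symplectic, its inverse is also $\cO(h^{-1/20})$. Taylor's formula gives $\phi_1(\Omega_j(a))\subset\Omega_{j+1}(a+\frac12)$ as long as $a^2h^{1/10}\ll1$. Choose $\chi_j\in S_{3/10}$ with values in $[0,1]$, equal to $1$ on $\Omega_j(2j+1)$ and supported in $\Omega_j(2j+2)$. Put $X_j=\Op_h(\chi_j)$. Then, uniformly in $j$,
\[
(I-X_{j+1})e^{-iP/h}X_j=\cO(h^\infty),\qquad\|I-X_j\|\le1+Ch^{2/5}.
\]
Let $v(0)$ be a normalized Gaussian at $\rho$, and $v(s)=e^{-isP/h}v(0)$. By induction, $v(s)$ is microlocalized within $o(1)$ of $\phi_s(\rho)$ for $0\le s\le t$. Consequently $\int_0^t\|(I-A)v(s)\|^2ds\le C(1+L)$.

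Take $\psi\in C_c^\infty((0,1))$ with $\int\psi^2=1$, and put
\[
u_z=(2\pi ht)^{-1/2}\int\psi(s/t)e^{isz/h}v(s)\,ds.
\]
By Plancherel's theorem $\int\|u_z\|^2dz=1$. Using also $\|(P-p(\rho))v(s)\|\le Ch^{1/2}$, we get
\[
\int\Big(\frac{t^2}{h^2}\|(P-z)u_z\|^2+\frac{t}{1+L}\|(I-A)u_z\|^2+\frac{|z-p(\rho)|^2}{h}\|u_z\|^2\Big)dz\le C.
\]
For some $z$ with $u_z\ne0$, the integrand is at most $C\|u_z\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{removal}]
(a) If $\Gamma_\delta$ were unbounded for every $\cU_0$ and $\delta$, a diagonal argument would give refocusing segments concentrating on $\gamma$. So $\Gamma_\delta$ is bounded for some choice, and the Main Theorem applies.

(b) Suppose a concentrating sequence has $m_k:=\max_{t\le t_k}\log J_t(\rho_k)=o(t_k)$. Define $h_k$ by $\log(1/h_k)=20m_k+50\log t_k=o(t_k)$. Since $\|d\phi_t\|\le J_t$, Proposition \ref{quasi} applies. It gives $z_k\to0$ and normalized $u_k$ for which the right side of \eqref{nolog} tends to $0$.
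\end{proof}

\subsection{Proof of Theorem \ref{dichotomy}(b)}
Near a point of tangency choose a flow box with symplectic coordinates $(s,\eta,y)$, $y\in\R^2$, centred at that point, in which $p=\eta$. Take it so small that it meets the closure of the homoclinic trajectory in a single arc. The transit map across the box is the identity in $y$.

For small energies $E$, the unstable manifold of the continued orbit arrives at the entry face along a curve $c_E^u$, and the stable manifold leaves the exit face along a curve $c_E^s$. These curves depend smoothly on $E$ and are tangent at $y=0$ when $E=0$. Choose points $y^u(E)\in c_E^u$ and $y^s(E)\in c_E^s$, smooth in $E$ and equal to $0$ at $E=0$. Let $e^u,e^s$ be the unit tangents there, equal at $E=0$, and let $\nu^s$ be a unit normal to $e^s$. There is a smooth family of rigid motions $Z_0(E)$, with $Z_0(0)=\mathrm{id}$, taking $(y^u,e^u)$ to $(y^s,e^s)$.

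We use the inclination lemma: after $m$ turns about the closed orbit, a transversal to $c_E^s$ at $y^s$ becomes $\cO(e^{-cm})$-close to $c_E^u$ in $C^1$, and likewise backwards in time. Intersecting this image with a transversal to $c_E^u$ at $y^u$ gives a trajectory of duration $\asymp m$ which runs outside the box from
\[
y_m^s=y^s+\cO(e^{-cm})\quad\text{to}\quad y_m^u=y^u+\cO(e^{-cm}).
\]
The differential of its transit map has the form
\[
M_m=\pm\|M_m\|\big(e^u\langle\nu^s,\cdot\rangle+\cO(e^{-cm})\big).
\]
If $R_\beta$ is rotation by $\beta$, then $\operatorname{tr}(R_\beta\,dZ_0\,M_m)=\|M_m\|(\pm\sin\beta+\cO(e^{-cm}))$. This vanishes for some $\beta=\cO(e^{-cm})$. Taking $E=1/m$, we obtain rigid motions $Z_m=Z_0(1/m)+\cO(e^{-cm})$ with
\[
Z_m(y_m^u)=y_m^s,\qquad\operatorname{tr}(dZ_m\,M_m)=0.
\]

The points $1/m$ are only polynomially close to each other. Hence there is a smooth family of rigid motions $Z(E)$ with $Z(0)=\mathrm{id}$ and $Z(1/m)=Z_m$ for large $m$. For small $E$, write $Z(E)$ as the time one map of a Hamiltonian $w_E(y)$, smooth in $E$, with $w_0=0$ and $w_E(0)=0$. Cut $w_E$ off to a small interval of energies. Define $\tilde p$ in the box by
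\[
\tilde p=\eta+\chi_1(s)\chi_2(y)w_{\tilde p}(y),
\]
and put $\tilde p=p$ elsewhere. Here $\chi_1,\chi_2$ are cutoffs with $\int\chi_1=1$ and $\chi_2=1$ near $0$, and $\supp\chi_2$ is so small that $|\chi_1\chi_2\partial_Ew_E|\le1/2$. Then $\tilde p$ is smooth, and $\tilde p=ap$ with $a>0$.

On $\{\tilde p=E\}$, for small $E$ and $y$, the transit map across the box is $Z(E)$. Thus $\tilde p$ has a closed orbit of energy $1/m$ and period $\asymp m$. In each period it spends a bounded time outside any fixed neighbourhood of $\gamma$. Its linearized Poincar\'e map has eigenvalues $\pm i$, so the fourth power of its $4\times4$ monodromy matrix is unipotent. Along this orbit we therefore have $\|d\phi_t\|\le(1+t)^3e^{C'm}$.

Given $h$, take $m=\lfloor\log(1/h)/(100C')\rfloor$ and $t=h^{-1/100}$. Then $(1+L)/t\le C/m$, and Proposition \ref{quasi} completes the proof.\qed

\section{An Application: Random Metrics}\label{random}

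Let $(X,g_0)$ be compact and real analytic. Let $u_j$ be a real orthonormal basis with $-\Delta_{g_0}u_j=\lambda_j^2u_j$. For any fixed $\epsilon_0>0$ put
\[
g_\omega=e^{2\beta_\omega}g_0,\qquad\beta_\omega=\epsilon_0\sum_j\omega_je^{-\sqrt{\lambda_j}}u_j,
\]
where the $\omega_j$ are independent and uniformly distributed in $[-1,1]$. We give $\Omega=[-1,1]^{\mathbb N}$ the product topology.

\begin{theorem}\label{ae}
For almost every $\omega$ and every closed hyperbolic geodesic of $g_\omega$, there are $\cU_0$ and $\delta,\kappa,C>0$ such that $\Gamma_\delta(T)\le C(1+T)^{1-\kappa}$. Consequently \eqref{power} holds, and \eqref{main} becomes
\[
\|u\|\le C\frac{\log(1/h)}h\|(P-z)u\|+C\big(\log(1/h)\big)^{(1-\kappa)/2}\|(I-A)u\|.
\]
\end{theorem}

We use the Gevrey class $G^2$. In a chart it is defined by the finiteness, for some $b$, of the submultiplicative norm $\sum_\alpha b^{-|\alpha|}\alpha!^{-2}\|\partial^\alpha F\|_\infty$, and it contains cutoff functions. Composition, the inverse function theorem, and solving ordinary differential equations preserve bounded subsets of $G^2$ \cite{Ko}. A family is bounded in $G^2(X)$ exactly when $|\langle F,u_j\rangle|\le Ce^{-c\sqrt{\lambda_j}}$ with uniform constants \cite{DR}. In particular the metrics $g_\omega$ are bounded in $G^2$.

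Regard all the unit speed geodesic flows as flows on the cosphere bundle $S^*X$, and identify $\cN$ with the contact distribution. Write $\rho\mapsto-\rho$ for reversal of direction. Fix $\omega^0$ and a closed hyperbolic geodesic of $g_{\omega^0}$, and let $\gamma$ be the union of its two lifts. Choose $\cU_0$, $\cU_1$, $|\cdot|$ and $\alpha$ as in \S\ref{humps}, with the sets and the norm invariant under reversal. The same choices serve for the continuation of $\gamma$ when $\omega$ lies in a small neighbourhood $\Omega'$ of $\omega^0$. Countably many such families contain all closed hyperbolic geodesics of all the $g_\omega$, so it suffices to treat one family.

For a geodesic segment $c:[t_-,t_+]\to X$ and a Jacobi field $v$ along it, let $Y$ be the projection of $v$ to $TX$. Then $Y\perp\dot c$ and $|v|\asymp|Y|+|Y'|$. Define
\[
\cF(\Theta)=\int_{t_-}^{t_+}d\Theta(Y(t))\,dt,\qquad\Theta\in C^\infty(X).
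\]

\begin{lemma}\label{sard}
If $\Omega'$ is small, then for almost every $\omega\in\Omega'$ the following holds for all $T\ge T_0(\omega)$. If the segment has length at most $2T$ and spends time at most $\sqrt T$ outside $\cU_0$, and if $\lambda_j\le T^2$, then
\begin{equation}\label{melnikov}
e^{-\sqrt{\lambda_j}}|\cF(u_j)|\le e^{\alpha T/8}\big(|v(t_-)|+|v(t_+)|\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $t_-=0$. Fix $j$, the integer part $N$ of $t_+$, the integer part of $T$, and all coordinates of $\omega$ except $s=\omega_j$. Consider the map $(\rho,s)\mapsto(\phi^s_1(\rho),s)$ on the $2n$-dimensional manifold $S^*X\times\R$, where $\phi^s_t$ is the geodesic flow with parameter $s$. Its derivatives are bounded for $|s|\le2$, uniformly in all these choices.

The proof of Lemma \ref{count}, with $\epsilon=\alpha/64$, applies to the points with $\omega\in\Omega'$ when $\Omega'$ is small: we simply record $s$ as well, to within $r_0$. By hyperbolicity, a stay lies in $\cU'$ except for a bounded time at each end. So our segments have $\nu=\cO(\sqrt T)$, and the corresponding pairs $(\rho,s)$ are covered by $e^{\alpha T/32+\cO(\sqrt T)}$ $N$-charts.

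The flow is generated by $H=e^{-\beta_\omega}|\xi|_{g_0}$ on $\{H=1\}$. Differentiate the trajectory along a unit vector in the domain of a chart, and call the results $w(t)$ and $\dot s$. By the definition of a chart, $|w(t_\pm)|\le C$. The field $w$ solves the linearized equation with source $\dot s$ times the Hamilton field of $\partial_sH=-\epsilon_0e^{-\sqrt{\lambda_j}}u_jH$. Let $\varpi$ be the symplectic form. Since $dH(v)=0$,
\[
\Big[\varpi(w,v)\Big]_{t_-}^{t_+}=\pm\,\dot s\,\epsilon_0e^{-\sqrt{\lambda_j}}\cF(u_j).
\]
Wherever \eqref{melnikov} fails, the function $s$ therefore has gradient $\cO(e^{-\alpha T/8})$ in the chart. By the quantitative Sard theorem, the bad values of $s$ have total measure at most $e^{-\alpha T/32+\cO(\sqrt T)}$. For each $T$ there are polynomially many $j$ and $N$. Fubini's theorem and the Borel-Cantelli lemma finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ae}]
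Fix $\omega$ as in Lemma \ref{sard}, and let $\mu(\ell)$ be the least weight of a hump of size $\ell$ on $S^*X$. By (C1), $\mu(\ell_0)>0$ for some $\ell_0$. We shall find $\kappa>0$ such that
\begin{equation}\label{goal}
\mu(\ell)\ge c\ell^\kappa,\qquad\ell\ge\ell_0.
\end{equation}
By homogeneity, the same bound then holds at nearby energies. By Lemma \ref{refocus}, on a refocusing segment the ratio $x=t/(1+L)$ is bounded or satisfies $t/x\ge cx^\kappa$. Hence $\Gamma_\delta(T)\le C(1+T)^{1/(1+\kappa)}$. After renaming $\kappa$, this and Corollary \ref{laplace} give the theorem.

Let $\eta>0$ be small, and choose $0<\kappa\le1/4$ with $\eta^\kappa\ge2/3$. The constants below are independent of $\eta$ and $\kappa$, and $o(T)$ refers to $T\to\infty$ with these fixed. Assume that \eqref{goal} fails. We show that an extremal hump violates \eqref{melnikov}.

\medskip\noindent{\bf Step 1: an extremal hump.}
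For large $S$, choose a hump which realizes the infimum of $\mu(\ell)\ell^{-\kappa}$ over $[\ell_0,S]$ to within a factor $10/9$. Write it as $[-T,T]$, with trajectory $\rho(t)$, Jacobi field $v$ satisfying $|v(0)|=1$, and weight $L$. As $S\to\infty$ we have $T\to\infty$ and $L\le T^\kappa$. Every hump of size $\ell\in[\ell_0,T]$ has weight at least $\frac9{10}(\ell/T)^\kappa L$. Hence disjoint humps in $[-T,T]$ with sizes $\ell_i\ge\ell_0$ satisfy
\begin{equation}\label{pack}
\sum_i(\ell_i/T)^\kappa\le10/9.
\end{equation}
Put $R=\eta T$. Since $[-R,R]$ is a hump and $\eta^\kappa\ge2/3$, we obtain the following.
\begin{itemize}
\item[(H1)] No hump of size $R$ has its centre in $2R<|t|\le T-R$.
\item[(H2)] Disjoint humps in $[-T,T]$ with sizes in $[\ell_0,2R]$ satisfy $\sum\ell_i\le4R$.
\end{itemize}

\medskip\noindent{\bf Step 2: the Jacobi field decays on both sides.}
Let $F=\log|v|$. It is Lipschitz, and $F\le\log2$ on $[-T,T]$. Divide $[3R,T-3R]$ into consecutive blocks of length $R$, discarding the remainder. By (H1), the sequence of maxima of $F$ on the blocks has no interior local maximum. So it is monotone on a union of blocks $[t',t'']$ of length at least $T/3$. We treat the decreasing case; the other is symmetric.

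Put $\overline F(t)=\max_{[t,t'']}F$. Suppose $t'\le t\le t''-4R$ and $F(t)<\overline F(t)$. The maximum is then attained at some $t_1\in(t,t+2R]$, and $[t,2t_1-t]$ is a hump. By (C1), $\rho(t_1)\notin\cU_1$. The times $t$ for which this hump has size less than $\ell_0$ have measure $o(T)$, by \eqref{visits}. The others have measure at most $40R$, by (H2) and Vitali's covering lemma.

At almost every remaining time $t\le t''-4R$ with $\rho(t)\in\cU_1$, we have $\overline F{}'=F'\le-\alpha$. So $\overline F$ drops by at least $\alpha(T/3-44R-o(T))$. Arguing in the same way for negative times, we find $t_-<0<t_+$ with
\begin{equation}\label{decay}
|t_\pm|\le T-3R,\qquad|v(t_\pm)|\le e^{-\alpha T/4}.
\end{equation}

Let $t_0$ maximize $|v|$ on $[t_-,t_+]$. Then $1\le|v(t_0)|\le2$ and $\rho(t_0)\notin\cU_1$. Since $F$ is Lipschitz and $\eta$ is small, $|t_0-t_\pm|\ge10R$. By (H1), $|t_0|\le2R$. Gronwall's inequality, together with the factor $2$ in the definition of a hump, gives $C_2$ such that for $1\le\ell\le10R$,
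\begin{equation}\label{copy}
d(\pm\rho(t),\rho(t_0))\le e^{-C_2\ell}\ \Longrightarrow\ t\text{ is the centre of a hump of size }\ell.
\end{equation}

\medskip\noindent{\bf Step 3: there are few close returns.}
Let $c(t)$ be the geodesic under $\rho(t)$. As $\rho(t_0)\notin\cU_1$, compactness gives $t_*=t_0+\cO(1)$ such that $c(t_*)$ is at a definite distance from the closed geodesic. Let $\mathcal B$ be a convex ball about $c(t_*)$ of small fixed radius $2r$. A stay can meet $\mathcal B$ only within a bounded time of its ends. So $c|_{[t_-,t_+]}$ passes through $\mathcal B$ at most $C(1+L)$ times.

Index by $i$ the passages other than the one through $t_*$. Let $d_i$ be the minimum of $d(\pm\rho(t),\rho(t_*))$ over the $i$th passage and both signs. Shifting the minimizing time by $\pm(t_0-t_*)$ gives a time $t_i$ with $d(\pm\rho(t_i),\rho(t_0))\le Cd_i$. Times with the same sign are separated by a fixed positive amount; here we count $t_0$ as having sign $+$. We claim that
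\begin{equation}\label{returns}
\sum_i\log^+(1/d_i)\le C\eta T.
\end{equation}

Fix $C_3\gg C_2$. Call $t_i$ an $\ell$-return if $d_i\le e^{-C_3\ell}$, and let $m(\ell)$ be the number of $\ell$-returns. Suppose two $\ell$-returns of the same sign, or one of sign $+$ and $t_0$, differ by $q\le\ell$. Then $d(\rho(t_0+q),\rho(t_0))\le Ce^{(C-C_3)\ell}$. Applying the flow to this inequality and summing, we conclude from \eqref{copy} that
\begin{equation}\label{periodic}
t_0+jq\text{ is the centre of a hump of size }\ell\text{ whenever }0\le jq\le\ell.
\end{equation}

First, $m(10R)=0$. Indeed, by \eqref{copy} and (H1), a $10R$-return would satisfy $|t_i-t_0|\le4R$. If its sign is $+$, then \eqref{periodic} gives a hump of size $R$ centred in $(2R,6R]$, contrary to (H1). If its sign is $-$, then at $t=(t_0+t_i)/2$ the covector $\rho(t)$ is arbitrarily close to $-\rho(t)$, which is impossible.

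Next let $T^{2/3}\le\ell\le10R$, and put $x=\ell/T$ and $\ell'=x\ell$. By \eqref{pack}, there are at most $\frac{10}9x^{-2\kappa}$ disjoint humps of size $\ell'$ in $[-T,T]$. If two $\ell$-returns of the same sign were within $3\ell'$ of each other, \eqref{periodic} would give at least $1/(6x)$ such humps. This is impossible because $x\le10\eta$ is small. So the $\ell$-returns of each sign are centres of disjoint humps of size $\ell'$, and $m(\ell)\le3x^{-2\kappa}$.

For $\ell<T^{2/3}$ we use $m(\ell)\le C(1+L)\le CT^{1/4}$. The sum in \eqref{returns} equals $C_3\int_0^\infty m(\ell)\,d\ell$, so it is at most
\[
o(T)+3C_3T\int_0^{10\eta}x^{-2\kappa}dx\le C\eta T.
\]

\medskip\noindent{\bf Step 4: a test function.}
Work in an analytic chart containing $\mathcal B$. After a rotation, the prolongation of the $i$th passage is a graph $x'=\psi_i(x_1)$, and we put $Q_i=|x'-\psi_i(x_1)|^2$. Write the passage through $t_*$ in the same way as $x'=\psi_*(x_1)$. Along it, let $\mathbf y(x_1)=d(x'-\psi_*(x_1))(Y)$, so that $|\mathbf y|\asymp|Y|$. Take a $G^2$ cutoff $\chi_*\ge0$ supported in $\mathcal B$ and equal to $1$ on the concentric ball of radius $r$. Set
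\[
\Theta=\chi_*\,\big\langle x'-\psi_*(x_1),\mathbf y(x_1)\big\rangle\prod_iQ_i.
\]
Then $d\Theta=0$ along all the other passages. Along the passage through $t_*$,
\[
d\Theta(Y)=\chi_*|\mathbf y|^2\prod_iQ_i\ge0.
\]

We need an elementary fact. Suppose $|Z''|\le C(|Z|+|Z'|)$ on a short interval containing $t_*$, and let $t_1$ minimize $|Z|$ there. Taylor's formula at $t_1$ gives
\[
|Z(t)|\ge c\big(|Z(t_*)|+|Z'(t_*)|\big)|t-t_1|.
\]
Apply this to $Y$, and to the difference of two nearly parallel geodesics written as graphs over a common axis. For geodesics making a definite angle, the corresponding lower bound on the distance is immediate. We find that on $|t-t_*|\le r$ the mean of $\log|Y|$ is at least $-C$, and the mean of $\log Q_i(c(t))$ is at least $2\log d_i-C$. By Jensen's inequality and \eqref{returns},
\[
\cF(\Theta)\ge C^{-1-L}\prod_id_i^2\ge e^{-C\eta T}.
\]

The function $\Theta$ is a product of $\cO(1+L)$ factors from a bounded subset of $G^2$. Hence $|\langle\Theta,u_j\rangle|\le e^{o(T)-c\sqrt{\lambda_j}}$. Also $|\cF(u_j)|\le CT(1+\lambda_j)^C$. In the expansion $\cF(\Theta)=\sum_j\langle\Theta,u_j\rangle\cF(u_j)$, the terms with $\sqrt{\lambda_j}>C'\eta T$ therefore contribute less than half, if $C'$ is large. Only polynomially many terms remain. So some $j$ with $\sqrt{\lambda_j}\le C'\eta T$ satisfies
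\[
e^{-\sqrt{\lambda_j}}|\cF(u_j)|\ge e^{-C''\eta T}.
\]
By \eqref{melnikov} and \eqref{decay}, the left side is at most $2e^{-\alpha T/8}$. For small $\eta$ and large $T$ this is a contradiction, and \eqref{goal} is proved.
\end{proof}

\end{document}
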